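\documentclass[10pt,twoside,twocolumn]{IEEEtran}
\usepackage{times,amssymb,amsmath,cite,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}{Example}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\E}{{\mathbb E}}

\begin{document}

\title{Repeat-Accumulate-Accumulate Codes Correct a Linear Number
of Errors in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider serial concatenations of a fixed short block code with two or more
randomly interleaved accumulators. The basic example is the ensemble of
repeat-accumulate-accumulate (RAA) codes. Bazzi, Mahdian and Spielman proved
that RAA codes are asymptotically good and asked whether they can be decoded
efficiently. We give a deterministic iterative algorithm that corrects every
pattern of a constant fraction of errors in time $O(N\log^2N)$, for almost all
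codes of length $N$ in the ensemble. It applies to two accumulators and any short
code of distance at least three, and to three accumulators and any short code of
distance two. In contrast, we show that the standard linear programming decoder
of an RAA code fails on some pattern of $o(N)$ errors, whatever the interleavers.
\end{abstract}

\section{Introduction}
Repeat-accumulate codes \cite{djm98} are encoded by repeating each message bit,
permuting the result, and computing its running sums modulo two. With a second
permutation and a second pass of running sums one obtains the RAA codes, which
have one of the simplest encoders among asymptotically good codes. This paper
addresses the efficient correction of worst-case errors with RAA codes and with
their generalizations, in which the repetition code is replaced by another short
code and more accumulators are allowed.

Earlier work on these codes falls into two groups. The first concerns the minimum
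distance. With one accumulator the distance is sublinear in the length
\cite{ku98,bms09}, while with two it becomes linear \cite{bms09,pfi03}. As more
accumulators are added, it approaches the Gilbert--Varshamov bound
\cite{ps03,rf09}. Versions with Hamming outer codes were studied in \cite{gl09}
and explicit interleavers in \cite{gm08}. More recently, fast encoding and good
distance have led to the use of RAA codes in proof systems \cite{blaze} and to
related codes with good duals \cite{br25}. The second group concerns random
errors. It includes thresholds of iterative decoding \cite{pfi03} and error bounds
for linear programming (LP) decoding with one accumulator \cite{fk02}.

Bazzi, Mahdian and Spielman \cite{bms09} asked whether RAA codes can be decoded
efficiently, by iterative decoding or otherwise. We consider the worst-case form of
this question, in which the linear distance is actually needed. To our knowledge,
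no polynomial-time algorithm has been shown to correct a constant fraction of
arbitrary errors with these codes.

For codes on expanders such algorithms are well known \cite{ss96,zem01}, and the
requirements on the graph have been steadily relaxed \cite{coss24,zg25}. In all of
these works a small set of errors violates a proportional number of checks. RAA
codes lack this property. A burst of errors of any length at the output of an
accumulator corresponds to at most two errors at its input, and so it violates a
bounded number of checks.

Our starting point is the method of Barg and Mazumdar \cite{bm09}, who analyzed
codes on graphs and hypergraphs with local codes of small distance. Their decoder
treats one part of the graph at a time. In place of a spectral gap they use the
independence of the permutations that define the parts: the probabilities that an
error set is bad for the separate parts multiply, and the product outweighs the
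number of error sets. We apply this idea to the two interleavers. The difficulty is
that there are about $(N/w)^w$ error sets of size $w$, while the second interleaver
contributes only a factor $2^{-O(w)}$. We therefore use the first part of the code
to move the error into a family of only $2^{O(w)}$ sets, at the price of
multiplying its weight by four. The second interleaver is good for this entire
family, and the second part of the code then divides the weight by eight.

The main part of the paper shows that, for almost all codes with at least two
accumulators, this procedure finds all the codewords within a linear distance of
any received word in time $O(N\log^2N)$. There is at most one such codeword if the
short code has distance at least three or if there are at least three accumulators.
This answers the question of \cite{bms09} and covers rates arbitrarily close to
one. The proportion of errors that we obtain is very small, and we have not tried
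to optimize it. In the last part we show that LP decoding does not have this
property: for RAA codes with repetition factor $q$ it fails on some pattern of
$O(N^{1-1/(2q)})$ errors.

\section{Code ensembles}
Let $A[n,Rn,d_0]$ be a fixed binary linear code with $R>0$ and $d_0\ge2$, called
the local code. Let $N=nm$ and let $C_0\subset\{0,1\}^N$ be the direct sum of $m$
copies of $A$. The accumulator $\Sigma$ and its inverse $D$ are the maps
$$
 (\Sigma x)_j=x_1+\dots+x_j,\qquad (Dx)_j=x_j+x_{j-1},
$$
where $x_0=0$ and words are added modulo two. We write $|x|$ for the Hamming weight
and note that $|Dx|\le2|x|$. A permutation $\pi$ of $[N]=\{1,\dots,N\}$ moves
coordinate $t$ of a word to position $\pi(t)$. Define
$$
 C_i=\Sigma\pi_iC_{i-1},\qquad i=1,\dots,l.
$$
The ensemble $\sS(A,l,m)$ consists of the codes $C_l$ obtained from independent
uniformly random permutations $\pi_1,\dots,\pi_l$. These codes have rate $R$ and
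are encoded in linear time. RAA codes correspond to $l=2$ and a repetition
code $A$.

Throughout, $A$ and $l$ are fixed, $m\to\infty$, and implicit constants may depend
on $A$ and $l$. ``Almost all'' means with probability $1-o(1)$. Logarithms are to
the base 2. Time is counted in operations on words of $O(\log N)$ bits.

We will view $C_1$ as a code on a graph. For $t\in[N]$ let $v(t)\in[m]$ be the
number of the block of $C_0$ that contains the coordinate $\pi_1^{-1}(t)$, and put
$v(N+1)=v(1)$. Let $G$ be the multigraph with vertex set $[m]$ and edge set $[N]$
in which edge $t$ joins $v(t)$ and $v(t+1)$. It is $2n$-regular, with loops counted
twice. We identify a word with its support, a set of edges. For an edge set $K$ let
$V(K)$ be the set of its endpoints, and put
$$
 \chi(K)=|V(K)|-|K|.
$$

A vertex $v$ is \emph{violated} by a word $x$ if the $v$th block of $\pi_1^{-1}Dx$
is not in $A$. Let $\nu(x)$ be the number of violated vertices. Then $x\in C_1$ if
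and only if $\nu(x)=0$, and $\nu(x+z)=\nu(x)$ for all $z\in C_1$. The following
facts are used repeatedly.

(F1) Whether $v$ is violated by $K$ depends only on the edges of $K$ incident to
$v$. In particular, $\nu(K)\le2|K|$.

(F2) A vertex $v$ of degree one in $K$ is violated by $K$, except possibly when
$v=v(1)$ and $K$ contains edge $N$. Indeed, the $v$th block of $\pi_1^{-1}DK$ then
has weight one.

(F3) Every $z\in C_1$ satisfies $\chi(z)\le0$. Indeed, by (F2) the sum of the
degrees is $2|z|\ge2|V(z)|-1$.

{\em Remark.} For the repetition code of length two, a description of $C_1$ by
cycles in a graph underlies \cite{fk02,gm08}. The distance bounds in
\cite{bms09,gm08} rest on the fact that $C_1$ has few words of low weight. We will
need the same fact for all edge sets with small $\chi$.

\section{Decoding algorithm for two accumulators}
Fix the constants
\begin{gather*}
 b=\lceil\log(350n^2)\rceil,\qquad \kappa=10^5nb,\\
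 \theta=2^{-60(\kappa+7)}/72,\qquad \gamma=\theta/320 .
\end{gather*}
Given a received word $y$, we seek all $z\in C_1$ such that
\begin{equation}\label{eq:near}
 |y+\Sigma\pi_2z|\le\gamma N .
\end{equation}
The decoder keeps an estimate $u$ of $z$ and a real number $w\le2\gamma N$ that
bounds $|u+z|$. With each $w$ we associate $H=\log(N/w)$ and the integers
$$
 h=\Big\lfloor\frac H{8b}\Big\rfloor,\;\;
 \lambda=\Big\lfloor\frac H{300nb}\Big\rfloor,\;\;
 \tau=\Big\lfloor\frac\lambda{50}\Big\rfloor,\;\;
 L=\Big\lfloor\frac{\theta N}w\Big\rfloor .
$$
Since $H\ge60\kappa$ and $\theta N/w\ge160$, we have
\begin{equation}\label{eq:floors}
 h\ge\frac H{16b},\qquad \tau\ge\frac H{30000nb},\qquad
 L\ge\frac{\theta N}{2w}.
\end{equation}
Edge $N$ is exceptional in (F2). For this reason the decoder tries both values of
$z_N$ and never changes this bit.

\vspace*{2mm}\emph{A. The outer step.}
This step uses only the code $C_1$. A \emph{move} is a connected set of at most $h$
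edges of $G$ that does not contain edge $N$. On input $(u,w)$ define
$$
 \Phi(x)=|x+u|+\lambda\,\nu(x).
$$
If $\nu(u)>2w$, declare a failure. Otherwise start from $x=u$ and replace $x$ by
$x+P$ as long as some move $P$ satisfies $\Phi(x+P)<\Phi(x)$. Return the final $x$.

\vspace*{2mm}\emph{B. The inner step.}
This step uses the received word. On input $(u,w)$ partition $[N]$, in a fixed way,
into intervals of lengths between $L$ and $2L$, called \emph{windows}. Let $\mu_i$
be the majority value of the word $y+\Sigma\pi_2u$ in the $i$th window, with ties
broken arbitrarily. A window $i$ other than the first and the last is
\emph{flagged} if $\mu_{i-1}\ne\mu_{i+1}$. An edge $t$ is \emph{suspect} if
$\pi_2(t)$ lies in a flagged window.

The suspect edges can form a constant proportion of all edges however small $w$ is,
so we filter them using $G$. A walk is \emph{nonbacktracking} if it never leaves a
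vertex through the edge-end by which it has just arrived. A \emph{witness} is a
nonbacktracking walk of $\tau$ edges such that in each of its initial segments at
least half of the edges, counted with multiplicity, are suspect. An edge is
\emph{marked} if it is the first edge of a witness. The step returns $u$ with all
the marked edges other than $N$ flipped.

The marked edges are found by message passing. For a directed edge $f$ put
$\sigma(f)=1$ if it is suspect and $\sigma(f)=-1$ otherwise. Let $F_1=\sigma$ and
$$
 F_{j+1}(f)=\sigma(f)+\min\{0,\max_{f'}F_j(f')\},
$$
where $f'$ runs over the nonbacktracking continuations of $f$. Then $F_j(f)$ is the
maximum, over nonbacktracking walks of length $j$ that start with $f$, of the
smallest partial sum of $\sigma$. An edge is marked exactly when $F_\tau\ge0$ for
one of its two directions. Thus the step takes time $O(N\tau)$.

\vspace*{2mm}\emph{C. The decoder.}
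Put $w_i=2^{1-i}\gamma N$, and let $r$ be the first index for which
$3w_r<\lambda(w_r)$. For large $N$ we have $1\le r=O(\log N)$. The inequality
$3w_{r-1}\ge\lambda(w_{r-1})$ implies that $w_r=\Omega(\log N)$. Let
$$
 T=\{x\in C_1:\ |x|\le k_0\},\qquad k_0=(\log N)/(4b).
$$
This table does not depend on $y$ and is stored with the code. We will see that
$T=\{0\}$ for almost all codes if $d_0\ge3$.

{\em Algorithm I} $(y)$. For each $a\in\{0,1\}$ do the following.
\begin{itemize}
\item Put $u=\pi_2^{-1}Dy$ and reset $u_N$ to $a$.
\item For $i=0,\dots,r-1$ apply to $u$ the outer step and then the inner step, both
with $w=w_i$.
\item Apply the outer step with $w=w_r$.
\item If no failure occurred and $u\in C_1$, output the words $z\in u+T$ that
satisfy (\ref{eq:near}).
\end{itemize}

\section{Number of correctable errors for the ensemble $\sS(A,2,m)$}
We first give conditions on the permutations under which Algorithm I succeeds for
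every $y$, and then show that almost all permutations meet them.

Given $w$ and an edge set $S$, call $t\in S$ \emph{crowded in $S$} if for some
other $t'\in S$ the positions $\pi_2(t)$ and $\pi_2(t')$ lie in the same window or
in adjacent windows. The conditions are as follows.

(C1) Every edge set $K$ with $1\le|K|\le N/4$ satisfies
$$-\chi(K)\le 2b|K|/\log(N/|K|).$$

(C2) For each $w\in\{w_0,\dots,w_{r-1}\}$, every edge set $S$ with
\begin{equation}\label{eq:S}
 |S|\le6w,\qquad \chi(S)\le3w/\tau
\end{equation}
has at most $w/20$ crowded edges.

(C3) $|T|\le\sqrt N$, and $C_2$ has at most $\log N$ words of weight at most
$2\gamma N$.

We will use (C1) in the form
\begin{equation}\label{eq:sparse}
 -\chi(K)\le4b|K|/H\quad\text{whenever } |K|\le\sqrt{wN}.
\end{equation}

The first lemma compares a local minimum of $\Phi$ with the codeword by cutting
their difference into small pieces. This way of analyzing local search is familiar
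from geometric approximation algorithms \cite{mr10,ch12}.

\begin{lemma}\label{lem:outer}
Assume (C1). Let $z\in C_1$, $|u+z|\le w$ and $u_N=z_N$. Then the outer step
returns a word $u'$ with $u'_N=z_N$ and
$$
 |u'+z|\le4w,\qquad \nu(u')\le3w/\lambda .
$$
On any input the step can be performed in time $O(N)$.
\end{lemma}
\begin{IEEEproof}
By (F1), $\nu(u)\le2w$. So there is no failure, and
$\Phi(u')\le\Phi(u)\le2\lambda w$. The set $K=u'+z$ does not contain edge $N$, and
\begin{equation}\label{eq:K}
 |K|\le w+\Phi(u')\le(2\lambda+1)w\le\sqrt{wN}.
\end{equation}

We construct a small set $X\subset K$ such that each component of $K\setminus X$
has at most $h$ edges. Let $K'$ be the union of the components of $K$ with more
than $h$ edges. There are at most $|K|/h$ of them. By (\ref{eq:sparse}), deleting
at most $4b|K|/H+|K|/h$ edges turns $K'$ into a forest. Root its trees. As long as
possible, choose a lowest vertex whose subtree has more than $h$ edges, and delete
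the at most $2n$ edges incident to it. Each such operation disposes of more than
$h$ edges, which are either deleted or left in components with at most $h$ edges.
So there are at most $|K|/h$ operations. By (\ref{eq:floors}) and $n\ge2$, the set
$X$ of all deleted edges satisfies
$$
 |X|\le\frac{4b|K|}H+\frac{(2n+1)|K|}h\le\frac{42nb|K|}H .
$$
Hence $(1+2\lambda)|X|\le3\lambda|X|\le|K|/2$.

The components $P_1,P_2,\dots$ of $K\setminus X$ are moves with no common vertices.
By (F1) their effects on $\Phi$ add up, and none of them decreases $\Phi(u')$.
Therefore
\begin{align*}
 \Phi(u')&\le\Phi\Big(u'+\sum_iP_i\Big)=\Phi(z+X)\\
 &\le w+(1+2\lambda)|X|\le w+|K|/2 .
\end{align*}
With the first inequality in (\ref{eq:K}), this gives $|K|\le4w$ and then
$\lambda\nu(u')\le\Phi(u')\le3w$.

It remains to bound the time. A connected set of at most $h$ edges that touches a
vertex $v$ is the edge set of a walk of length $2h$ from $v$. So there are at most
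$(2n)^{2h}\le2^{bh}\le2^{H/8}$ such sets. Keep a queue of vertices, initially the
violated ones. Remove a vertex from the queue and try all the moves that touch it.
If one of them decreases $\Phi$, perform it and put all its vertices in the queue.
Every improving move touches a queued vertex: this is true for $x=u$, and the
effect of a move changes only when a move sharing a vertex with it is performed.
Since $\Phi$ is an integer, at most $2\lambda w$ moves are performed. After an
initialization in time $O(N)$, the search takes time
$O(\lambda wh^22^{H/8})=O(w2^H)=O(N)$.
\end{IEEEproof}

\begin{lemma}\label{lem:inner}
Assume (C1) and (C2), let $N$ be large, and let $w\in\{w_0,\dots,w_{r-1}\}$.
Suppose that $z\in C_1$ satisfies (\ref{eq:near}) and that
$$
 u_N=z_N,\qquad |u+z|\le4w,\qquad \nu(u)\le3w/\lambda .
$$
Then the inner step returns a word $u'$ with $u'_N=z_N$ and $|u'+z|\le w/2$.
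\end{lemma}
\begin{IEEEproof}
Let $K=u+z$, and let $n_1$ be the number of vertices of degree one in $K$. By (F2),
$n_1\le3w/\lambda$. Summing the degrees, we get
\begin{equation}\label{eq:chiK}
 \chi(K)\le n_1/2\le w/\tau .
\end{equation}
We also have $\tau\le w$, because $\lambda\le3w$. Let $M$ be the set of marked
edges. Since $N\notin K$, it suffices to prove that $|K+M|\le w/2$. We do this in
three steps.

\vspace*{.05in}Step 1. Call an edge \emph{misjudged} if it is suspect and not in
$K$, or in $K$ and not suspect. We claim that any set $S\supset K$ satisfying
(\ref{eq:S}) contains at most $w/10$ misjudged edges.

We have $y+\Sigma\pi_2u=\Sigma\pi_2K+E$, where $E=y+\Sigma\pi_2z$ has weight at
most $\gamma N$. Call a window noisy if $E$ has at least $L/2$ ones in it. By
(\ref{eq:floors}) there are at most $2\gamma N/L\le w/80$ noisy windows. Call a
window unreliable if it is the first, the last, or adjacent to a noisy one. There
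are at most $2+w/40\le w/20$ of these.

By (C2), at most $w/20$ edges are crowded in $S$. The other edges of $S$ are sent
by $\pi_2$ to distinct windows, so at most $w/20$ of them fall in unreliable
windows. Let $t$ be any remaining edge of $S$, and let $i$ be its window. The
windows $i-1,i,i+1$ contain no point of $\pi_2(K)$ except possibly $\pi_2(t)$. Thus
$\Sigma\pi_2K$ is constant on each of the windows $i\pm1$, and the two constants
differ exactly when $t\in K$. These windows are not noisy, so the constants equal
$\mu_{i\pm1}$. Hence $t$ is not misjudged, which proves the claim.

\vspace*{.05in}Step 2. We show that $|M\setminus K|\le w/5$. Start from $S=K$.
While $|S\setminus K|<w$ and some marked edge lies outside $S$, take a witness for
that edge. Add to $S$ the longest initial segment $P$ of the witness that consists
of distinct edges outside $S$.

The segment $P$ is nonempty and connected, so it increases $\chi(S)$ by at most
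one. If $|P|<\tau$, the next edge of the witness lies in $S$ or in $P$. In the
first case $P$ touches $V(S)$. In the second case $P$ contains a cycle, because a
nonbacktracking walk in a tree does not repeat an edge. In both cases $\chi(S)$
does not increase.

At the end $|S\setminus K|\le w+\tau\le2w$, so $\chi(S)\le\chi(K)+2w/\tau$. By
(\ref{eq:chiK}), the set $S$ satisfies (\ref{eq:S}). At least half of the edges of
each added segment are suspect, and therefore misjudged. Step 1 now gives
$|S\setminus K|\le w/5$. In particular, the process must have stopped because
$M\subset S$.

\vspace*{.05in}Step 3. We bound $|K\setminus M|$. Since
$\sum_{v\in V(K)}(\deg_Kv-2)=-2\chi(K)$, at most $n_1-2\chi(K)$ vertices have
degree three or more in $K$. So at most $2n_1-2\chi(K)$ vertices have odd degree.
By Euler's theorem and (\ref{eq:sparse}), $K$ splits into edge-disjoint closed
trails and at most
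$$
 n_1-\chi(K)\le3w/\lambda+16bw/H\le4w/\lambda
$$
open trails. Orient the trails. From each edge of $K$ follow its trail for $\tau$
edges, going around a closed trail repeatedly if necessary. This gives a
nonbacktracking walk of length $\tau$, except for at most $4w\tau/\lambda\le0.08w$
starting edges near the ends of open trails.

If the walk from $t$ is not a witness, then $t$ begins a segment of at most $\tau$
edges, more than half of which are not suspect. On an open trail take the first
such $t$ and its segment, then the first such $t$ beyond this segment, and so on.
The chosen segments are disjoint and cover all such $t$. So the number of these $t$
is at most twice the number of nonsuspect edges on the trail. The same bound holds
for a closed trail: apply the argument to $j$ turns around it, divide by $j$, and
let $j\to\infty$. By Step 1 with $S=K$, at most $w/10$ edges of $K$ are not
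suspect. Hence $|K\setminus M|\le0.08w+w/5$, and $|K+M|\le0.48w$.
\end{IEEEproof}

\begin{proposition}\label{prop:dec}
Assume (C1)--(C3) and let $N$ be large. For every $y$, Algorithm I outputs exactly
the words $z\in C_1$ that satisfy (\ref{eq:near}), in time $O(N\log^2N)$. There are
at most $\log N$ such words. The table $T$ can be computed in time
$O(N^{5/4}\log N)$.
\end{proposition}
\begin{IEEEproof}
Fix such a word $z$ and consider the run with $a=z_N$. Initially
$|u+z|\le|D(y+\Sigma\pi_2z)|\le w_0$. By Lemmas \ref{lem:outer} and
\ref{lem:inner}, after iteration $i$ we have $|u+z|\le w_{i+1}$. The last outer
step gives $\nu(u)\le3w_r/\lambda(w_r)<1$, so $u\in C_1$. It also gives
$|u+z|\le4w_r<\frac43\lambda(w_r)\le k_0$. Thus $z\in u+T$, and $z$ is output. Two
words of $C_2$ within distance $\gamma N$ of $y$ differ by a word of weight at most
$2\gamma N$, so (C3) bounds the size of the list.

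There are $O(\log N)$ steps, each taking time $O(N\log N)$. For $x\in T$ the word
$\Sigma\pi_2x$ is a union of at most $k_0$ intervals. Once the weights of all the
prefixes of $y+\Sigma\pi_2u$ are tabulated, condition (\ref{eq:near}) for $u+x$ is
tested in time $O(\log^2N)$.

To compute $T$, list the at most $m2^{bk_0}\le N^{5/4}$ connected sets of at most
$k_0$ edges, and keep those that belong to $C_1$. By (F1), every component of a
word of $T$ is among them. So $T$ is generated from $0$ by adding these words one
at a time and discarding duplicates and sums of weight above $k_0$. This takes
$O(|T|^2\log^2N)$ further operations.
\end{IEEEproof}

We turn to the random ensemble. The next lemma shows that the expected number of
edge sets of a given size is governed by $\chi$.

\begin{lemma}\label{lem:count}
Let $1\le k\le N/4$ and let $s$ be an integer. The expected number of edge sets $K$
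with $|K|=k$ and $\chi(K)=s$ is at most $2^{bk}(N/k)^s$. For $\chi(K)\le s$ the
expected number is at most twice this bound.
\end{lemma}
\begin{IEEEproof}
At most $\binom Nj2^k$ sets $K\subset[N]$ of size $k$ consist of $j$ maximal cyclic
intervals. For such a set, $V(K)$ is the image under $v$ of exactly $k+j\le2k$
positions. Reveal the values of $v$ at these positions one by one. Whatever the
earlier values are, the next one repeats one of them with probability at most
$2kn/(N-2k)\le4nk/N$. The equality $\chi(K)=s$ means that there are exactly $j-s$
repetitions, so it requires $0\le j-s\le2k$. Its probability is at most
$2^{2k}(4n)^{2k}(k/N)^{j-s}$. Thus the expectation is at most
$$
 (128n^2)^k\Big(\frac Nk\Big)^s\sum_j\binom Nj\Big(\frac kN\Big)^j
 \le(128e\,n^2)^k\Big(\frac Nk\Big)^s ,
$$
and $128e\,n^2\le2^b$. The second claim follows by summing a geometric series.
\end{IEEEproof}

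We also need a standard estimate for the accumulator (cf.~\cite{djm98,bms09}). If
$|x|=k\ge1$, $0<\delta\le1$ and $\pi$ is uniformly random, then
\begin{equation}\label{eq:acc}
 \Pr(|\Sigma\pi x|\le\delta N)\le(2e\sqrt\delta)^k .
\end{equation}
To see this, note that $\Sigma\pi x$ has $\lceil k/2\rceil$ runs of ones, the last
of which ends at $N$ if $k$ is odd. The word is determined by the starting points
of the first $\lfloor k/2\rfloor$ runs and by the partial sums of the run lengths.
Hence at most
$$
 \binom N{\lfloor k/2\rfloor}\binom{\lfloor\delta N\rfloor}{\lceil k/2\rceil}
 \le\frac{(2N\sqrt\delta)^k}{k!}
$$
of the $\binom Nk\ge(N/k)^k$ equally likely words have weight at most $\delta N$.
This gives (\ref{eq:acc}).

Let $Z(\delta)$ be the number of nonzero words of $C_2$ of weight at most
$\delta N$, where $\delta\le2\gamma$. Each of them comes from a word of $C_1$ of
weight $k\le2\delta N$. By (F3), Lemma \ref{lem:count}, (\ref{eq:acc}) and the
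independence of $\pi_1$ and $\pi_2$,
\begin{equation}\label{eq:Z}
 \E Z(\delta)\le2\sum_{k\ge1}\big(2^{b+1}e\sqrt\delta\big)^k ,
\end{equation}
where the $k$th term accounts for the words of $C_1$ of weight $k$. The ratio of
this series is at most $1/4$. So $\E Z(\delta)\le1$ and
$\E Z(\delta)=O(\sqrt\delta)$.

We can now prove the main result for two accumulators.

\begin{theorem}\label{thm:two}
Let $d_0\ge2$. Almost all codes in the ensemble $\sS(A,2,m)$ have the following
property. For every received word, Algorithm I finds all the codewords within
distance $\gamma N$ of it in time $O(N\log^2N)$, and there are at most $\log N$ of
them.
\end{theorem}
{\em Remark.} The only randomness is in the choice of the code. The errors may
depend on the permutations and on the transmitted word.

\begin{IEEEproof}
By Proposition \ref{prop:dec}, it is enough to show that each of (C1)--(C3) fails
with probability $o(1)$.

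\vspace*{.05in}Condition (C1). Fix $k$, and let $j\ge1$ be the least integer greater
than $2bk/\log(N/k)$. Then $2^{bk}\le(N/k)^{j/2}$. By Lemma \ref{lem:count}, a set
of size $k$ with $\chi\le-j$ exists with probability at most
$$
 2(k/N)^{j/2}\le2\min\{2^{-bk},\sqrt{k/N}\}.
$$
Use the second bound for $k\le\log N$ and the first for larger $k$. The sum over
$k$ tends to zero.

\vspace*{.05in}Condition (C2). Fix $w$. Whether $S$ satisfies (\ref{eq:S}) depends
only on $\pi_1$, and its number of crowded edges depends only on $\pi_2$. As in
\cite{bm09}, the two probabilities multiply.

We first count the sets. A set of size $k$ has $\chi\le k$. For
$s=\min\{k,\lfloor3w/\tau\rfloor\}$ we have
$$
 (N/k)^s=2^{Hs}(w/k)^s\le2^{90000nbw}\,2^w,
$$
by (\ref{eq:floors}) and the inequality $(w/k)^k\le e^{w/e}$. Summing the bound of
Lemma \ref{lem:count} over $k\le6w$, we find that the expected number of nonempty
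sets satisfying (\ref{eq:S}) is at most $4\cdot2^{\kappa w}$.

Now fix $S$ with $|S|\le6w$ and reveal $\pi_2(t)$, $t\in S$, one at a time. Call
$t$ a collision if its window is equal or adjacent to the window of an earlier
edge. Whatever the earlier values are, this has probability at most
$6w\cdot6L/(N-6w)\le72\theta$. A crowded edge that is not a collision lies within
one window of a later collision. Three consecutive windows contain at most two
edges that are not collisions. So the number of crowded edges is at most three
times the number of collisions, and it exceeds $w/20$ with probability at most
$$
 2^{6w}(72\theta)^{w/60}=2^{-(\kappa+1)w}.
$$
Thus (C2) fails for this $w$ with probability at most $4\cdot2^{-w}$. There are
$O(\log N)$ values of $w$, and all of them are $\Omega(\log N)$.

\vspace*{.05in}Condition (C3). By (F3) and Lemma \ref{lem:count},
$\E|T|=O(2^{bk_0})=O(N^{1/4})$. Also $\E Z(2\gamma)\le1$. Both parts of the
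condition follow from Markov's inequality.
\end{IEEEproof}

\section{Number of correctable errors for the ensemble $\sS(A,l,m)$}
In this section we allow any number $l\ge2$ of accumulators and pass from lists to
unique decoding. Put $\gamma_l=2^{2-l}\gamma$. Linear growth of the distance is
known for the usual local codes \cite{bms09,rf09,gl09}. We include a proof in order
to cover every $A$ with the constant that we need.

\begin{lemma}\label{lem:dist}
Let $d_0,l\ge2$, and suppose that $d_0\ge3$ or $l\ge3$. Then almost all codes in
$\sS(A,l,m)$ have distance greater than $2\gamma_lN$. If $d_0\ge3$, then also
$T=\{0\}$ for almost all codes.
\end{lemma}
\begin{IEEEproof}
Since $|Dx|\le2|x|$, the distances satisfy $d(C_i)\ge d(C_{i-1})/2$. So it suffices
to show that $d(C_2)>2\gamma N$ if $d_0\ge3$, and that $d(C_3)>\gamma N$ if
$d_0\ge2$.

Let $d_0\ge3$ and $0\ne z\in C_1$. Some block of $\pi_1^{-1}Dz$ is a nonzero word
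of $A$, so some vertex has degree at least three in $z$. If $z$ does not contain
edge $N$, then (F2) gives $\chi(z)\le-1$. By Lemma \ref{lem:count}, the expected
number of such words of weight $k\le k_0$ is at most $2^{bk+1}k/N$. The same bound
holds for the words that contain edge $N$. Indeed, they satisfy $\chi\le0$, and the
distribution of $G$ is invariant under cyclic shifts of the edge labels. Summing
over $k$, we get $\Pr(T\ne\{0\})=O(N^{-3/4}\log N)$. The terms with $k>k_0$ in
(\ref{eq:Z}) add up to $o(1)$. Hence $Z(2\gamma)=0$ for almost all codes.

Now let $d_0\ge2$. A nonzero word of $C_3$ of weight at most $\gamma N$ has the form
$\Sigma\pi_3x$ with $x\in C_2$ and $1\le|x|\le2\gamma N$. By (\ref{eq:Z}) with
$\delta=N^{-1/2}$, the code $C_2$ has a nonzero word of weight at most $\sqrt N$
with probability $O(N^{-1/4})$. By (\ref{eq:acc}), the expected number of such
words $x$ with $|x|>\sqrt N$ is at most $2^{-\sqrt N}\E Z(2\gamma)=o(1)$.
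\end{IEEEproof}

\begin{theorem}\label{thm:main}
Let $d_0,l\ge2$. For almost all codes in the ensemble $\sS(A,l,m)$, all the
codewords within distance $\gamma_lN$ of any received word can be found
deterministically in time $O(N\log^2N)$. If $d_0\ge3$ or $l\ge3$, then every
pattern of at most $\gamma_lN$ errors is corrected. No preprocessing is needed if
$d_0\ge3$. If $d_0=2$, the code is preprocessed once in time $O(N^{5/4}\log N)$.
\end{theorem}
\begin{IEEEproof}
Apply to the received word the maps $\pi_i^{-1}D$ for $i=l,l-1,\dots,3$. Together
they take $C_l$ bijectively to $C_2$ and multiply distances by at most $2^{l-2}$.
Run Algorithm I on the result. By Theorem \ref{thm:two}, it returns at most
$\log N$ words of $C_1$, and their encodings include every word of $C_l$ within
distance $\gamma_lN$ of the received word. Encode each of them in time $O(N)$ and
keep those within this distance. The remaining claims follow from Lemma
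\ref{lem:dist} and Proposition \ref{prop:dec}.
\end{IEEEproof}

In the remaining case $d_0=l=2$, inequality (\ref{eq:Z}) shows that for each
$\delta\le\gamma$ all patterns of at most $\delta N$ errors are corrected with
probability $1-O(\sqrt\delta)-o(1)$ over the ensemble.

\begin{example}
Theorem \ref{thm:main} gives unique decoding of a constant fraction of errors for
RAA codes of every rate $1/q$, $q\ge3$, and for rate $1/2$ with three accumulators.
Rates close to one are obtained from the Hamming code of length $n=2^j-1$ with two
accumulators, where $R=1-j/n$, or from the single parity-check code with three
accumulators, where $R=1-1/n$.
\end{example}

\section{Number of errors correctable by linear programming}
It is natural to ask whether a standard decoder would serve in place of
Algorithm~I. Consider the LP decoder of $C_2$ obtained, following
\cite{fk02,fwk05}, by replacing each local constraint with its convex hull. Its
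variables are real vectors $p^{(0)},p^{(1)},p^{(2)}\in[0,1]^N$. Each block of
$p^{(0)}$ must lie in the convex hull of $A$. For $i=1,2$ and $j\in[N]$, the triple
$$
 \big(p^{(i)}_{j-1},\;p^{(i)}_j,\;(\pi_ip^{(i-1)})_j\big),
 \quad\text{where } p^{(i)}_0=0,
$$
must lie in the convex hull of the binary triples of even weight. This means that
each entry is at most the sum of the other two, and that the sum of all three is at
most 2. The decoder minimizes $\sum_j|p^{(2)}_j-y_j|$.

\begin{proposition}
Suppose that no coordinate of $A$ is identically zero, and that the zero word is
transmitted. For all permutations $\pi_1,\pi_2$ there is a pattern of
$O(N^{1-1/(2d_0)})$ errors for which the transmitted word is not an optimal
solution of the linear program.
\end{proposition}
\begin{IEEEproof}
We first find a light word of $C_1$ by a pigeonhole argument, as in \cite{bms09}.
Place a fixed word of $A$ of weight $d_0$ in one block of $C_0$. Each of the $m$
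choices of the block gives, after $\pi_1$, an ordered $d_0$-tuple of positions. Cut
$[N]$ into $Q=\lceil m^{1/d_0}\rceil-1$ intervals of length at most
$\lceil N/Q\rceil$. Since $Q^{d_0}<m$, two of the tuples visit the same sequence of
intervals. Accumulating the sum of the two permuted words, we obtain a nonzero
$z\in C_1$ of weight $k\le d_0\lceil N/Q\rceil=O(N^{1-1/d_0})$.

For an integer $\rho\ge1$ let $E_\rho$ be the set of $j\in[N]$ such that $\pi_2z$
has a one in $(j-\rho,j]$. Then $1\le|E_\rho|\le k\rho$ and
$|E_{2\rho}|\le2|E_\rho|$. Let $\rho\ge2$ be the least power of two with
$\rho|E_\rho|\ge2N$. By minimality,
$$
 |E_\rho|^2\le4|E_{\rho/2}|^2\le4\cdot\frac{k\rho}2\cdot\frac{4N}\rho=8kN .
$$
So the indicator vector $y$ of $E_\rho$ has the required weight.

Put $\eta=1/(4\rho)$. Regarding binary words as real vectors, define
$$
 p^{(0)}=\tfrac14\pi_1^{-1}Dz+\eta\mathbf 1,\qquad
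 p^{(1)}=\tfrac14z+\eta\mathbf 1 .
$$
This pair satisfies the block constraints and the constraints for $i=1$, since it
is a convex combination of the feasible pairs $(\pi_1^{-1}Dz,z)$,
$(\frac12\mathbf 1,\frac12\mathbf 1)$ and $(0,0)$. Next put $p^{(2)}_j=\eta+g_j$
for $j\in[N]$, where $g_0=0$ and
$$
 g_j=\begin{cases}1/4&\text{if }(\pi_2z)_j=1,\\
 \max\{0,g_{j-1}-\eta\}&\text{otherwise.}\end{cases}
$$
In both cases
$|p^{(2)}_j-p^{(2)}_{j-1}|\le(\pi_2p^{(1)})_j\le p^{(2)}_j\le3/8$,
so the constraints for $i=2$ hold as well.

The support of $g$ is $E_\rho$. On it, $g$ is made of initial segments of the
sequence $\frac14,\frac14-\eta,\dots,\eta$, each of which has average greater than
$1/8$. Therefore the cost of this solution minus the cost of the zero word equals
$$
 \sum_{j\notin E_\rho}p^{(2)}_j-\sum_{j\in E_\rho}p^{(2)}_j
 <\frac N{4\rho}-\frac{|E_\rho|}8\le0 .
$$
\end{IEEEproof}

\section{Conclusion}
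Almost all RAA codes with repetition factor at least three, and their analogues
built from other short codes, can be decoded from a constant fraction of worst-case
errors in nearly linear time. The LP decoder of the same RAA codes corrects only a
vanishing fraction. The proof extends the counting method of \cite{bm09} from
parallel to serial concatenation, where the first interleaver limits the number of
possible errors and the second makes each of them visible. Our constant $\gamma$ is
far below the relative distance of the codes. It remains open to obtain a radius
comparable to that distance, and to reduce the decoding time to $O(N)$.

\end{document}
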